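\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\E}{\mathbb E}\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}\newcommand{\ud}{\mathrm d}\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}\newcommand{\al}{\alpha}\newcommand{\vfi}{\varphi}
\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}\newcommand{\cB}{\mathcal B}\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}\newcommand{\bv}{\mathbf v}\newcommand{\one}{\mathbf 1}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lem}[Th]{Lemma}
\newtheorem{propo}[Th]{Proposition}
\newtheorem{claim}[Th]{Claim}
\theoremstyle{definition}\newtheorem{rmk}[Th]{Remark}
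\numberwithin{equation}{section}

\title[Band matrices with infinite variance]{Complete delocalization and GOE statistics for band matrices with infinite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N\times N$ random band matrices with band-width $W\ge N^\mu$ whose entries have a symmetric law with a regularly varying tail of index $\al\in(1,2)$. In any bounded window of the rescaled spectrum, every eigenvector is shown to be spread over at least $\min(N,W^2)^{1-o(1)}$ coordinates. When $W\ge N^{1/2+\eps}$, these eigenvectors are therefore completely delocalized. We prove that most of them are then also equidistributed, and that the local eigenvalue statistics at every fixed energy are those of the GOE. The delocalized half of the $W^2$ law of Fyodorov and Mirlin thus holds without a finite variance.

\medskip\noindent\textsc{R\'esum\'e.} Nous \'etudions des matrices bande de largeur $W\ge N^\mu$ dont les coefficients ont une queue d'indice $\al\in(1,2)$. Aux \'energies born\'ees, chaque vecteur propre s'\'etale sur au moins $\min(N,W^2)^{1-o(1)}$ coordonn\'ees. Si $W\ge N^{1/2+\eps}$, les statistiques locales sont celles du GOE.
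\end{abstract}
\maketitle

\section*{Introduction}

The eigenvectors of a large random symmetric matrix can become localized because its entries are confined to a band, or because they have too few moments. This article is about matrices having both features.

For a band of width $W$, Fyodorov and Mirlin \cite{FM} predicted a localization length of order $W^2$ in the bulk, hence a transition at $W\approx\sqrt N$. After many partial results, such as \cite{EK,BYY}, this is now established for light tails:\\
-- for $W\ge N^{1/2+\eps}$, complete delocalization and Wigner--Dyson statistics were proved by Yau and Yin \cite{YY} for Gaussian entries, and by Erd\H os and Riabov \cite{ER} for general entries with all moments;\\
-- localization on the scale $W^2$ was proved by Drogin \cite{Drogin} for block band matrices whose entries have a smooth density and four moments. In the Gaussian case, Poisson statistics and the critical window are treated in \cite{FZ,GR}.

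Full matrices with tail index $\al<2$ were introduced by Cizeau and Bouchaud \cite{CB}. Their limiting spectral law $\mu_\al$ was found by Ben Arous and Guionnet \cite{BAG}; see also \cite{BDG}. Bordenave and Guionnet \cite{BG} proved partial delocalization for $\al>1$. Aggarwal, Lopatto and Yau \cite{ALY} then obtained complete delocalization and GOE statistics at nonzero energies, for $\al\in(1,2)$ and entries close to a stable law. For $\al<1$, a localized phase appears at large finite energies \cite{TBT,BG,ABL}.

Benaych-Georges and P\'ech\'e \cite{BGP} asked what role moments play in the delocalization of band matrices. For $W=N^\mu$ and $\al<2(1+\mu^{-1})$, they showed that each extreme eigenvector is carried by two coordinates. For larger $\al$, they gave lower bounds on localization lengths, which stay below $W$. When the variance is infinite and $W=o(N)$, we know of no result on the other eigenvectors or on the bulk local statistics. It is not obvious that the scale $W^2$ should survive. Indeed, a few entries dominate each row, the diagonal entries of the resolvent remain random in the limit, and the semicircle law, around which \cite{YY,ER} expand, is lost.

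We prove that, for every $\al\in(1,2)$ and at all bounded energies, the localization length is at least $\min(N,W^2)^{1-o(1)}$. For $W\ge N^{1/2+\eps}$, we also obtain quantum unique ergodicity and GOE statistics. No density and no expansion of the tail are assumed. We do not prove the matching localization statement for $W\ll\sqrt N$.

The proof has two parts. First, the entries smaller than a threshold $h$ behave as if they contained a Gaussian matrix of variance $t\approx h^{2-\al}$ per row. Such a component bounds the resolvent entries by about $1/t$, and $h/t$ is small precisely when $\al>1$. Replacing small entries by Gaussians is an idea of \cite{ALY}, where two moments are matched. We match an arbitrary number of them, as is done for Wigner matrices in \cite{EKol}. The comparison error then drops below any power of $N$, even though $h=W^{-\delta}$ with $\delta$ as small as we wish. As a result, every later estimate may lose powers of $t$.

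Second, we add the Gaussian band component continuously to the heavy tailed remainder. We use the characteristic flow and the cancellation due to the Ward identity, following \cite{YY}. The idea of closing this flow with two resolvents, through operator and Hilbert--Schmidt norms of resolvent blocks, is due to Lai and Yang \cite{LY}; see also \cite{FYY}. In those works the flow starts from a scalar resolvent. Here it starts from one that is not explicit, and we use only its translation invariance, its finite range and a lower bound on its imaginary part. We get that lower bound by applying the comparison at all scales $h$. The passage from ergodicity to local statistics follows the strategy of \cite{XYYY}.

Section \ref{sec:results} contains the statements. Section \ref{sec:prelim} constructs and analyses the matrix with a Gaussian component. The theorems are proved in Sections \ref{sec:deloc} and \ref{sec:goe}, and four auxiliary results are proved in the appendix.

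\medskip
\noindent{\bf Notation.} An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, its probability is at least $1-N^{-D}$ for large $N$. Estimates holding w.o.p. uniformly in a spectral parameter are made simultaneous by a polynomial net, without further comment. We write $X\lesssim Y$ for $|X|\le CY$. We denote by $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\infty\to\infty}$ the operator, Hilbert--Schmidt and maximal row sum norms, and by $M\circ M'$ the entrywise product. The letter $G$ denotes the resolvent of the matrix under discussion, and $|G|=(GG^*)^{1/2}$.

\section{The results}\label{sec:results}

Fix $\al\in(1,2)$ and $\mu\in(0,1)$. Let $A_N=[a_{ij}]$ be a real symmetric matrix indexed by $\Z_N=\Z/N\Z$, with $|i-j|$ the cyclic distance. We assume the following.

i) There is an integer $W$ with $N^\mu\le W<N/2$ such that $a_{ij}=0$ when $|i-j|>W$.

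ii) Up to the symmetry of $A_N$, the other entries are independent copies of a symmetric variable $a$, not depending on $N$, and $x\mapsto\p(|a|\ge x)$ is regularly varying with index $-\al$.

Set
\[
H=A_N/b,\qquad b=\inf\{x:\ \p(|a|\ge x)\le(2W+1)^{-1}\}.
\]
Let $\lambda_k$ be the eigenvalues of $H$ and $\bv_k$ any associated orthonormal basis. The mean spectral measure of $H$ converges to $\mu_\al$, which has a continuous and everywhere positive density $\rho_\al$ (Proposition \ref{prop:density}).

\begin{Th}[Delocalization]\label{th:deloc}
Let $I$ be a compact interval and $\eps>0$. Then w.o.p.
\[
\max_{k:\,\lambda_k\in I}\|\bv_k\|_\infty^2\le\frac{N^\eps}{\min(N,W^2)} .
\]
\end{Th}

\begin{rmk}
Thus no such eigenvector has a positive fraction of its mass on fewer than $N^{-2\eps}\min(N,W^2)$ coordinates. Since $I$ is arbitrary, the bound holds for all but $o(N)$ eigenvectors, with probability tending to one. It cannot hold for all of them, by \cite[Th. 1.1]{BGP}.
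\end{rmk}

For $x\in\Z_N$, let $P_x$ be the diagonal matrix with entries $P_x(i)=1/W$ for $i\in\{x+1,\dots,x+W\}$ and $0$ elsewhere. Then $\Tr P_x=1$ and $\sum_xP_x=1$. For $\eta>0$, define
\[
\ell(\eta)=\min(N,W\eta^{-1/2}),\qquad \vfi(\eta)=\frac1{\eta\,\ell(\eta)} .
\]

\begin{Th}[Local law and diffusion]\label{th:local}
Let $I$ be a compact interval and $\eps>0$. W.o.p., for all $x,y$ and all $z=E+\ii\eta$ with $E\in I$ and $N^\eps/\min(N,W^2)\le\eta\le N^{-\eps}$,
\[
|\im\Tr P_xG(z)-\pi\rho_\al(E)|\le\eps,\qquad
\Tr P_xGP_yG^*\le N^\eps\vfi(\eta)\Big(1+\frac{|x-y|}{\ell(\eta)}\Big)^{-10}.
\]
\end{Th}

\begin{rmk}
We have $\eta\sum_y\Tr P_xGP_yG^*=\im\Tr P_xG$. The theorem therefore says that the mass of $|G_{ij}|^2$ is spread over the diffusive length $\ell(\eta)$, up to factors $N^{o(1)}$ in both directions.
\end{rmk}

\begin{Th}[Wide bands]\label{th:goe}
Suppose that $W\ge N^{1/2+\eps}$ for some $\eps>0$.

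a) For each compact interval $I$, there is $c>0$ such that, for large $N$ and all $x$,
\[
\E\sum_{k:\,\lambda_k\in I}\big(N\langle\bv_k,P_x\bv_k\rangle-1\big)^2\le N^{1-c}.
\]

b) For each $E\in\R$, $k\ge1$ and $O\in C_c^\infty(\R^k)$, the quantity
\[
\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}O\big(N\rho_\al(E)(\lambda_{i_1}-E),\dots,N\rho_\al(E)(\lambda_{i_k}-E)\big)
\]
converges to the integral of $O$ against the $k$-point function of the GOE bulk process with unit density.
\end{Th}

\section{A preliminary result: band matrices with a Gaussian component}\label{sec:prelim}

Since $\al>1$, we can fix $\theta\in(2-\al,1)$. Let $\delta>0$ be small, let $L=W^\delta$, and let $n$ be a large integer. We always choose $\delta$ first, then $n$, and then let $N\to\infty$. We write $X\prec Y$ if $|X|\le L^CY$ for large $N$, with \emph{a constant $C$ that depends neither on $\delta$ nor on $n$}. Set
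\[
S_{ij}=\sum_xP_x(i)P_x(j)=W^{-2}(W-|i-j|)_+ .
\]

\subsection{Construction and comparison}
Let $h\in[1/L,h_0]$ and $t=h^\theta$. Let $\xi$ have the law of a band entry of $H$ conditioned to lie in $[-h,h]$. Let $g$ be a standard Gaussian variable, independent of everything else.

\begin{lem}\label{lem:match}
If $h_0=h_0(n)$ is small and $N$ is large, then for each $\sigma^2\le2t/W$ there is a symmetric variable $\xi_0$ such that $\xi_0+\sigma g$ and $\xi$ have the same moments up to order $2n+1$. Its law has a density with values in $[1/2,3/2]$ with respect to that of $\xi$.
\end{lem}

\begin{proof}
Let $\mathrm{He}_k$ be the Hermite polynomials of variance $\sigma^2$, so that $\E\,\mathrm{He}_k(x+\sigma g)=x^k$. We need $\E\xi_0^{2k}=\E\,\mathrm{He}_{2k}(\xi)$ for $k\le n$. As $\sigma\le h$, this differs from $\E\xi^{2k}$ by $O(\sigma^2h^{2k-2})$, and by $0$ if $k=0$.

We look for a density $1+Q(\xi^2/h^2)\one_{|\xi|>h/2}$, with $Q$ a polynomial of degree $n$. Let $p=\p(|\xi|>h/2)$, and let $\varpi$ be the law of $\xi^2/h^2$ given $|\xi|>h/2$. The conditions read $\int Q(u)u^k\,\ud\varpi=c_k$ for $0\le k\le n$, with $c_k=O(\sigma^2/(h^2p))$. Put $\gamma=(\theta-2+\al)/2>0$. Potter's bounds \cite{BGT} give $p\gtrsim h^{\gamma-\al}/W$, so $c_k=O(h^\gamma)$. Since $hb\ge b/L\to\infty$, the law $\varpi$ converges, uniformly in $h$, to a law with a density. Its moment matrix therefore has a bounded inverse, and $Q=O(h^\gamma)$ on $[0,1]$.
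\end{proof}

Let $\cB=\{(i,j):|H_{ij}|>h\}$. Define $H_0$ by keeping the entries of $H$ in $\cB$ and replacing each other band entry by an independent copy of $\xi_0$, with $\sigma^2=t(1+\delta_{ij})S_{ij}$. Put $S^\circ_{ij}=S_{ij}\one_{(i,j)\in\cB}$ and $\tilde S=S-S^\circ$. Given $H_0$, let $V_s$ be a symmetric matrix of independent Brownian motions with variances $s(1+\delta_{ij})\tilde S_{ij}$, and set
\[
H'=H_0+V_t .
\]
Both $H_0$ and $H'$ have independent symmetric entries, and their laws are translation invariant. W.o.p., $\cB$ has at most $L^3$ elements in each row. Karamata's theorem gives $\E\xi^2\lesssim1/W$, so by Taylor's formula
\begin{equation}\label{eq:swap}
|\E f(H_{ij})-\E f(H'_{ij})|\le C_n\,h^{2n}W^{-1}\|f^{(2n+2)}\|_\infty .
\end{equation}
Except in Sections \ref{sec:conc} and \ref{sec:density}, we take $h=1/L$, so that $t=L^{-\theta}$.

\begin{lem}\label{lem:compare}
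Let $z_1,\dots,z_k$ satisfy $|\im z_a|\ge N^{-2}$, and let $\beta<1$. Suppose that $\max_{a,i,j}|G_{ij}(z_a)|\le L^\beta$ w.o.p., either for $H$, or for $H'$ and every large $n$. Let $\cP$ be a polynomial in the $G_{ij}(z_a)$, of bounded degree and with polynomially bounded coefficients. Then for every $D$, if $n$ is large enough,
\[
|\E\cP(H)-\E\cP(H')|\le N^{-D},
\]
and both matrices satisfy $\max|G_{ij}(z_a)|\le L$ with probability at least $1-N^{-D}$.
\end{lem}

\begin{proof}
Let $\Lambda=L^{(1+\beta)/2}$, and fix an integer $p$ with $N^{1/p}\le L^{(1-\beta)/4}$. Take a smooth $\chi:\R\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
\Phi=\chi\Big(\sum_{a,i,j}|G_{ij}(z_a)/\Lambda|^{2p}\Big).
\]
For the matrix satisfying the hypothesis, $\Phi=1$ w.o.p. On the support of $\Phi$, all resolvent entries are at most $2\Lambda$, so their $q$th derivatives in one matrix entry are $O(\Lambda^{q+1})$. By H\"older's inequality, the bound
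\[
|\partial^q(\Phi\cP)|\le C_qN^{C}(N^{1/p}\Lambda)^q
\]
holds everywhere, with $C$ independent of $q$. Now $hN^{1/p}\Lambda\le L^{-(1-\beta)/4}$. Exchanging the entries one at a time and using \eqref{eq:swap}, we see that $\E[\Phi\cP]$ changes by less than any prescribed power of $N$, once $n$ is large. The case $\cP=1$ gives the last assertion. It also allows us to remove $\Phi$, since $\cP$ is polynomially bounded.
\end{proof}

\subsection{The flow}
Fix a compact interval $I$. Let $t'\in[t-N^{-1/2},t]$ and $z=E+\ii\eta$, with $E\in I$ and $1/N\le\eta\le t$. Put $m_0(\zeta)=\E(H_0-\zeta)^{-1}_{11}$. There is a unique $z_0\in\C^+$ with $z_0=z+t'm_0(z_0)$ \cite{Biane}. Set $\bar m=m_0(z_0)$ and $\rho=\im\bar m$. Then $|\bar m|\le t'^{-1/2}$, and by Proposition \ref{prop:density},
\begin{equation}\label{eq:rho}
\rho=\pi\rho_\al(E)+o(1)\quad\text{uniformly, so that }\rho\asymp1 .
\end{equation}
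For $0\le s\le t'$, define $z_s=z_0-s\bar m$ and
\[
\eta_s=\im z_s,\quad\ell_s=\ell(\eta_s),\quad\vfi_s=\vfi(\eta_s),\quad w_s(x)=(1+|x|/\ell_s)^{-10},
\]
\[
d_s=W^{-2/5}+\vfi_s^{9/10},\qquad e_s=\vfi_s^{7/8}+\min(\vfi_s,N/W^2)^{1/5}.
\]
The quantities $\ell_s,\vfi_s,w_s,d_s,e_s$ are nondecreasing in $s$, while $\ell_s^2\eta_s$ is nonincreasing and at most $W^2$. Moreover $\eta_0\asymp t$, $\vfi_s\ge1/W$, $t'-s\lesssim\eta_s$ and $\int_0^{t'}\ud s/\eta_s\lesssim\log N$.

In Section \ref{sec:goe} we shall need a small additional GOE component of variance $\tau$. Let $\Gamma_s$ be an independent symmetric matrix Brownian motion that vanishes before time $t'-\eta$. After that time, its entries have variance $\kappa(1+\delta_{ij})/N$ per unit time, where $\kappa=\tau/\eta$. For Theorems \ref{th:deloc} and \ref{th:local}, one can take $\tau=0$.

Set $H_s=H_0+V_s+\Gamma_s$ and $G=(H_s-z_s)^{-1}$, and define
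\[
m_x=\Tr P_xG,\qquad T_{xy}=\Tr P_xGP_yG^*,\qquad R_{xy}=\Tr P_xGP_yG,
\]
\[
Y_{xy}=P_x^{1/2}GP_y^{1/2},\qquad\omega=\max_{x,y}\|Y_{xy}\| .
\]
The matrices $T$ and $R$ are symmetric, and $T_{xy}=\|Y_{xy}\|_\HS^2$. The Ward identity $GG^*=\im G/\eta_s$ gives
\begin{equation}\label{eq:ward}
\sum_yT_{xy}=\|P_x^{1/2}G\|_\HS^2=\frac{\im m_x}{\eta_s},\qquad\|P_x^{1/2}G\|^2\le\frac\omega{\eta_s}.
\end{equation}
For $K\in\{T,R\}$, let $\bar K_0$ be the expectation of $K$ at time $0$, and let $\bar K_s=\bar K_0(1-s\bar K_0)^{-1}$. These circulant matrices solve $\partial_s\bar K=\bar K^2$, and $\bar T_s$ has row sums $\rho/\eta_s$. They are estimated in Lemma \ref{lem:kernels}.

\begin{Th}\label{th:flow}
For each $r\ge0$ there is a constant $C_*(r)$, independent of $\delta$ and $n$, with the following property. Suppose that $\vfi(\eta)\le L^{-C_*(r)}$. Suppose also that either $\tau=0$, or $\tau\le L^r/N$ and $\eta\le W^2/(LN^2)$. Then w.o.p., for all $s\le t'$ and all $x,y$,
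\[
|m_x-\bar m|\le d_s,\quad\omega\prec\vfi_s,\quad (T-\bar T_s)_{xy}\prec e_s\vfi_sw_s(x-y),\quad (R-\bar R_s)_{xy}\prec e_s\vfi_s .
\]
Moreover, at time $t'$, we have $\max_i|G_{ii}|\lesssim1/t$ w.o.p.
\end{Th}

\begin{proof}
We condition on an $H_0$ for which $\cB$ has at most $L^3$ elements per row and the bounds of Lemma \ref{lem:conc} hold at $z_0$. We omit the index $s$ when no confusion can arise.

\medskip
\noindent\emph{Step 1: the equations.} We leave out $\Gamma$ until the end of Step 2. For a matrix $M$, write $M^{(u)}=P_u^{1/2}MP_u^{1/2}$. Then
\[
\frac{\ud V\,M\,\ud V}{\ud s}=\sum_uP_u\Tr(P_uM)+\cN(M),\qquad\cN(M)=\tilde S\circ M^{\mathsf T}-\diag(S^\circ\diag M).
\]
The martingale $\int\Tr(M\,\ud V)$ has bracket at most $2\sum_u\|M^{(u)}\|_\HS^2$ per unit time. The Cauchy--Schwarz inequality, together with the Schur test for the term in $S^\circ$, gives
\begin{equation}\label{eq:N}
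|\Tr M_1\cN(M_2)|\le(1+L^3)\sum_u\|M_1^{(u)}\|_\HS\|M_2^{(u)}\|_\HS .
\end{equation}
By It\^o's formula,
\begin{equation}\label{eq:ito}
\ud G=-G\,\ud V\,G+G\cD G\,\ud s,\qquad\cD=\sum_u(m_u-\bar m)P_u+\cN(G).
\end{equation}
Since $S\circ G=\sum_uP_u^{1/2}Y_{uu}P_u^{1/2}$ and $|G_{ij}|\le W\omega$, we have $\|\cN(G)\|\prec\omega$.

Let $G^\#=G^*$ if $K=T$, and $G^\#=G$ if $K=R$. Then
\begin{equation}\label{eq:K}
\ud K=(K^2+\cE)\,\ud s+\ud\cM .
\end{equation}
Here $\cE_{xy}$ is the sum of $\Tr P_xG\cD GP_yG^\#$, of the analogous term coming from $G^\#$, and of $\Tr\big[G^\#P_xG\,\cN(GP_yG^\#)\big]$. The increment $\ud\cM_{xy}$ is the sum of $-\Tr(GP_yG^\#P_xG\,\ud V)$ and of its analogue. Both $\cE$ and $\cM$ are symmetric.

\medskip
\noindent\emph{Step 2: the error terms.} Put $\Delta=T-\bar T$ and $\Delta^+=R-\bar R$, and define
\[
[X]_s=\max\big(\eta_s\|X\|_{\infty\to\infty},\ \vfi_s^{-1}\max_{x,y}|X_{xy}|\big).
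\]
Let $C_1=C_0+8$, with $C_0$ as in Lemma \ref{lem:kernels}. Let $s^*$ be the first time at which one of the bounds
\begin{equation}\label{eq:boot}
|\Delta_{xy}|\le e^{3/4}\vfi\,w(x-y),\qquad[\Delta^+]_s\le e^{3/4},\qquad|m_x-\bar m|\le d,\qquad\omega\le L^{C_1}\vfi
\end{equation}
fails. At time $0$ we have $\omega\le1/(W\eta_0)$, and Lemma \ref{lem:conc} gives
\[
m_x-\bar m\prec W^{-1/2},\qquad \Delta_{xy},\ \Delta^+_{xy}\prec e_0\vfi_0w_0(x-y).
\]
So \eqref{eq:boot} holds at time $0$, with room to spare.

\begin{claim}\label{cl:err}
Before time $s^*$, we have $\|\cD\|\prec d$ and, for $K=T,R$,
\[
\cE_{xy}\prec\frac{e\vfi\,w(x-y)}{\eta_s},\qquad\frac{\ud\langle\cM_{xy}\rangle}{\ud s}\prec\frac{(e\vfi\,w(x-y))^2}{\eta_s}.
\]
\end{claim}

\noindent\emph{Proof of the claim.} The bound on $\cD$ is immediate. We have $\|Y_{ab}\|_\HS^2\prec\vfi\,w(a-b)$. Put $\chi=\vfi^{-1/5}$ if $\ell<N$, and $\chi=1$ if $\ell=N$. Using $\|Y_{ab}\|\le\omega^{3/5}\|Y_{ab}\|_\HS^{2/5}$ in the first case and $w\asymp1$ in the second, we get
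\[
\|Y_{ab}\|\prec\chi\vfi\,w(a-b)^{1/5},\qquad\text{where}\quad\sum_aw(a)^{1/5}\lesssim\ell=\frac1{\vfi\eta_s}.
\]
Write $\cD=\sum_{|u-v|\le2W}P_u\cD P_v$, and note that $\|P_u^{1/2}\cD P_v^{1/2}\|\le\|\cD\|/W$. For each pair $(u,v)$, one of $w(x-u)$ and $w(v-y)$ is $O(w(x-y))$. We bound the corresponding block and the block $(y,x)$ in Hilbert--Schmidt norm, and the third block in operator norm. This gives
\[
\Tr P_xG\cD GP_yG^\#\prec d\cdot\chi\vfi\ell\cdot\vfi\,w(x-y)=d\chi\,\frac{\vfi\,w(x-y)}{\eta_s}.
\]
In both cases $d\chi\lesssim e$, because $\vfi$ and $N/W^2$ are at least $1/W$, and because $\ell<N$ means $\vfi<N/W^2$.

By \eqref{eq:N}, the last term of $\cE_{xy}$ and the rate of the bracket are controlled respectively by
\[
\sum_u\|Y_{xu}\|\|Y_{xu}\|_\HS\|Y_{uy}\|\|Y_{uy}\|_\HS\qquad\text{and}\qquad\sum_u\|Y_{uy}Y^\#_{yx}Y_{xu}\|_\HS^2 ,
\]
where $Y^\#$ denotes the blocks of $G^\#$. If $\ell<N$, we use one operator norm, on the shorter of the legs $xu$ and $uy$, and Hilbert--Schmidt norms elsewhere. This gives the required bounds with $\chi\vfi^{1/2}=\vfi^{3/10}\le e$ in place of $e$. If $\ell=N$, we use two operator norms and \eqref{eq:ward}, which gives them with $\vfi\le e$ in place of $e$.

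It remains to account for $\Gamma$. When it is active, $\ell=N$, $\kappa\prec\vfi$, $1/N=\vfi\eta_s$, and
\[
\ud\Gamma\,M\,\ud\Gamma=\kappa N^{-1}(\Tr M+M^{\mathsf T})\,\ud s .
\]
So $\cD$ gains a matrix of norm $\prec\vfi$. By \eqref{eq:ward}, that matrix contributes $\prec\vfi\,(\omega/\eta_s)^{1/2}\eta_s^{-1/2}\vfi^{1/2}\prec\vfi^2/\eta_s$ to $\cE_{xy}$. The new cross variation contributes $\lesssim\kappa/(N\eta_s^2)\prec\vfi^2/\eta_s$. The rate of the bracket gains $\lesssim\kappa N^{-1}(\omega/\eta_s)^2T_{xy}\prec\vfi^5/\eta_s$. \hfill$\square$

\medskip
In Steps 3 to 5, we fix a deterministic time $s'\le t'$, stop all stochastic integrals at $s^*$, and bound them w.o.p. by Lemma \ref{lem:mart}. The conclusions hold on the event $s'\le s^*$. A prime on $\eta,\ell,\vfi,w,d,e$ indicates the value at time $s'$.

\medskip
\noindent\emph{Step 3: operator norms.} By \eqref{eq:ward} and \eqref{eq:ito}, the drift of $Y_{xy}$ has norm at most $\|\cD\|\omega/\eta_s\prec d\vfi/\eta_s$. Let $Z$ be the martingale part of $Y_{xy}$, and put $M=GP_yG^*\ge0$. Replacing $\tilde S$ by $S$ can only increase the nonnegative matrix $\ud V\,M\,\ud V$. Since $\|M^{(u)}\|\le\Tr M^{(u)}=T_{uy}$, we get $\ud V\,M\,\ud V\le2\max_uT_{uy}\,\ud s$. Hence
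\[
\ud Z\,\ud Z^*\le2\max_uT_{uy}\,\frac{\omega}{\eta_s}\,\ud s\le4L^{C_0+C_1}\frac{\vfi^2}{\eta_s}\,\ud s ,
\]
up to a term $\prec\vfi^3\,\ud s/\eta_s$ coming from $\Gamma$. The same bound holds for $\ud Z^*\ud Z$. We conclude that $\omega\le L^{C_1-1}\vfi'$ at time $s'$.

\medskip
\noindent\emph{Step 4: the quantities $R$ and $m_x$.} The propagator of $\partial_s-\bar R_s$ from $s$ to $s'$ is $U^+=1+(s'-s)\bar R_{s'}$. For all $s$, it is bounded entrywise by the matrix $\bar U=(\delta_{xy}+|\bar R_{s'}(x,y)|)$, whose row sums are $\prec1$. By \eqref{eq:K},
\[
\Delta^+_{s'}=U^+\Delta_0^+U^++\int_0^{s'}U^+\big[((\Delta^+)^2+\cE)\,\ud s+\ud\cM\big]U^+ .
\]
By Claim \ref{cl:err}, the initial term, the term in $\cE$ and the martingale are entrywise $\prec e'\vfi'\,\bar Uw'\bar U$, where $w'$ is viewed as a circulant matrix. Also $[(\Delta^+)^2]_{s'}\le[\Delta^+]_s^2/\eta_s\le e^{3/2}/\eta_s$. Hence $[\Delta^+]_{s'}\prec e'$.

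By \eqref{eq:ito}, the vector $\upsilon=(m_x-\bar m)_x$ has drift $\bar R\upsilon+\Delta^+\upsilon$, plus a vector with entries $\prec\vfi/\eta_s$. Each coordinate has bracket at most $2\sum_u\|Y_{ux}Y_{xu}\|_\HS^2\prec\vfi^2/\eta_s$ per unit time, to which $\Gamma$ adds $\prec\vfi^3/\eta_s$. Duhamel's formula gives, at time $s'$,
\[
m_x-\bar m\prec W^{-1/2}+e'^{3/4}d'+\vfi'\lesssim\vfi'^{1/10}d' .
\]

\medskip
\noindent\emph{Step 5: the quantity $T$.} The propagator $U=1+(s'-s)\bar T_{s'}$ is large on constant vectors, so we remove row sums. For a symmetric matrix $X$, let $X^\bullet=X-\diag(X\one)$. By \eqref{eq:ward}, the entries of $J=\diag(\Delta\one)$ are at most $d/\eta_s$ in modulus. The matrix $\bar T\Delta^\bullet+\Delta^\bullet\bar T$ has zero row sums, so
\[
\ud\Delta^\bullet=(\bar T\Delta^\bullet+\Delta^\bullet\bar T+\tilde\cE^\bullet)\,\ud s+\ud\cM^\bullet,\qquad\tilde\cE=\cE+\Delta^2+\bar TJ+J\bar T .
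\]
Since $w*w\lesssim\ell w$ and $d\lesssim e$, the matrix $\tilde\cE$ obeys the same bound as $\cE$. If $f$ and $g$ are the rows $x$ and $y$ of $U$, then
\begin{equation}\label{eq:dirichlet}
(UX^\bullet U)_{xy}=-\frac12\sum_{a,b}X_{ab}(f_a-f_b)(g_a-g_b).
\end{equation}

\begin{claim}\label{cl:prop}
For $s\le s'$ and $x\ne y$, we have $\displaystyle\sum_{a,b}|f_a-f_b||g_a-g_b|\,\vfi\,w(a-b)\prec\vfi'w'(x-y)$.
\end{claim}

\noindent\emph{Proof of the claim.} Write $\langle a\rangle=\min(|a|,\ell')$. For $j=1,2$,
\begin{equation}\label{eq:conv}
\sum_b\langle a-b\rangle^jw(a-b)\,w'(b-y)\lesssim\ell^{j+1}w'(a-y).
\end{equation}
Indeed, $w'(b-y)\lesssim w'(a-y)$ unless $|a-b|\ge|a-y|/2\ge\ell'$. In that case $\langle a-b\rangle^jw(a-b)\lesssim\ell'^j(\ell/\ell')^{10}w'(a-y)$, and we use $\sum_bw'(b)\lesssim\ell'$.

Now write $f=\delta_x+k$. By Lemma \ref{lem:kernels} and the bound $s'-s\lesssim\eta_s\le W^2/\ell^2$,
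\[
|k_a-k_b|\prec\ell^{-2}\langle a-b\rangle\big(w'(x-a)+w'(x-b)\big).
\]
The same decomposition holds for $g$. The two Dirac masses together contribute $2\vfi\,w(x-y)$. By \eqref{eq:conv}, the mixed terms contribute $\prec\vfi\,w'(x-y)$, and the last term contributes
\[
\prec\vfi\,\ell^{-1}(w'*w')(x-y)\lesssim\vfi\,\frac{\ell'}{\ell}\,w'(x-y).
\]
Finally, $\vfi\ell'/\ell\le\vfi'$ because $\ell'^2\eta'\le\ell^2\eta_s$. \hfill$\square$

\medskip
We apply Duhamel's formula to $\Delta^\bullet$, with \eqref{eq:dirichlet} and the two claims. For the bracket of the martingale we use Minkowski's inequality. This gives $\Delta_{xy}\prec e'\vfi'w'(x-y)$ at time $s'$, for $x\ne y$.

The bound extends to $x=y$. Indeed, $(G^*P_xG)_{ii}\le W\omega^2$ for all $i$, so $|T_{xx}-T_{x,x+1}|\le\omega^2\prec\vfi'^2$. The corresponding increment of $\bar T$ is $\prec W^{-2}\le\vfi'^2$.

\medskip
\noindent\emph{Step 6: end of the bootstrap.} We have $e\lesssim\vfi^{1/20}e^{3/4}$. So, if $C_*(r)$ is large, Steps 3 to 5 improve each bound in \eqref{eq:boot} by a factor $2$. W.o.p., they do so at all points $s'\le s^*$ of a grid with mesh $N^{-100}$. Also w.o.p., $\|H_s-H_{s'}\|\le N^2|s-s'|^{1/3}$ for all $s,s'$. Therefore \eqref{eq:boot} never fails, and the improved bounds hold at all times.

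\medskip
\noindent\emph{Step 7: diagonal entries.} Let $s=t'$ and fix $i$. Let $\mathbf h$ be the $i$th column of $H_{t'}$ with its diagonal entry set to zero. Let $G^{[i]}$ be the resolvent of the corresponding minor, extended by zero. Schur's formula gives $|G_{ii}|^{-1}\ge\mathbf h^{\mathsf T}(\im G^{[i]})\mathbf h$.

Choose $x$ so that $i$ is at the centre of the support of $P_x$. Let $\Pi$ be the coordinate projection that removes $i$ and the indices $j$ with $(i,j)\in\cB$. Given $H_0$ and the minor, $\mathbf h$ is the sum of a centred Gaussian vector with covariance $\frac t4\Pi P_x$ and of an independent vector. By Anderson's inequality, $\mathbf h^{\mathsf T}(\im G^{[i]})\mathbf h$ stochastically dominates $\frac t4\sum_k\beta_kg_k^2$. Here the $g_k$ are independent standard Gaussians, and the $\beta_k\ge0$ are the eigenvalues of $\Pi P_x^{1/2}(\im G^{[i]})P_x^{1/2}\Pi$.

This last matrix differs from $\im Y_{xx}$ by a matrix of rank at most $2L^3+4$. W.o.p., $\im Y_{xx}$ has trace at least $\rho/2$ and norm at most $L^{-5}$. By interlacing, $\sum_k\min(\beta_k,1/L)\ge\rho/4$ w.o.p. This event depends only on $H_0$ and on the minor. On it, $\sum_k\beta_kg_k^2\ge\rho/8$ with conditional probability at least $1-e^{-cL}$.
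\end{proof}

\section{Proof of Theorems \ref{th:deloc} and \ref{th:local}}\label{sec:deloc}

Take $\tau=0$ and $t'=t$. Define $\eta_*$ by $\vfi(\eta_*)=L^{-C_*(0)}$. Then $\eta_*\prec1/\min(N,W^2)$, and $\eta_*\le t$ if $\delta$ is small. We apply Theorem \ref{th:flow} at height $\eta_*$, on a neighbourhood of $I$. W.o.p., the spectral measure of $H'$ at any site gives mass $O(\eta_*/t)$ to each interval of length $\eta_*$ in that neighbourhood. Summing over these intervals, we get
\begin{equation}\label{eq:entries}
\max_{i,j}|G_{ij}(z)|\le\max_i|G(z)|_{ii}\lesssim L^\theta\log N\qquad(\re z\in I,\ \im z\ge\eta_*)
\end{equation}
for $H'$. As $\theta<1$, Lemma \ref{lem:compare} applies at all these points.

\subsection{Eigenvectors}
In Lemma \ref{lem:compare}, $D$ is arbitrary, and $H$ does not depend on $n$. So the resolvent of $H$ satisfies $|G_{ii}(E+\ii\eta_*)|\le2L$ w.o.p., simultaneously for all $i$ and all $E\in I$. For $\lambda_k\in I$, it follows that
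\[
\bv_k(i)^2\le\eta_*\im G_{ii}(\lambda_k+\ii\eta_*)\prec\frac1{\min(N,W^2)} .
\]
Taking $\delta$ small in terms of $\eps$ proves Theorem \ref{th:deloc}.

\subsection{The resolvent}
If $\delta$ is small, the domain of Theorem \ref{th:local} satisfies $\eta_*\le\eta\le t$. On it, $d_{t}\le N^{-2c}$ for some $c>0$. By Theorem \ref{th:flow} and Lemma \ref{lem:kernels}, the matrix $H'$ satisfies w.o.p.
\[
|m_x-\bar m|\le N^{-2c},\qquad T_{xy}\le N^{\eps/2}\vfi(\eta)w_t(x-y).
\]
For any fixed $k$, Lemma \ref{lem:compare} transfers to $H$ the resulting bounds on $\E|m_x-\bar m|^{2k}$ and $\E T_{xy}^k$, up to a factor $3$. Markov's inequality with $k$ large, together with \eqref{eq:rho}, proves Theorem \ref{th:local}. \hfill$\square$

\section{Proof of Theorem \ref{th:goe}}\label{sec:goe}

We may assume that $\eps\le1/4$. Set
\[
\tau=L^{C_*(0)+1}/N,\qquad\psi=N^{-\eps/10},\qquad\eta_1=1/(N\psi).
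\]
The exponent $\delta$ is taken small enough for all factors $L^C$ to be negligible with respect to fixed powers of $\psi$. Let $\Gamma$ be an independent GOE matrix, with variances $(1+\delta_{ij})/N$. Consider the matrices
\begin{equation}\label{eq:family}
\hat H=H_0+V_{t'}+\sqrt{\tau'}\,\Gamma,\qquad t-N^{-1/2}\le t'\le t,\quad0\le\tau'\le\tau .
\end{equation}
Theorem \ref{th:flow} applies to them at all heights between $L^C/N$ and $N^{-1+3\eps/2}$, for a suitable $C$. We cover longer intervals by shorter ones. Thus w.o.p., for all intervals $J$ in a fixed compact set,
\[
\one_J(\hat H)_{ii}\prec N^{-1}+|J|,\qquad\|P_x^{1/2}\one_J(\hat H)P_x^{1/2}\|\prec N^{-1}+|J|N^{-3\eps/2}.
\]
By a dyadic decomposition, for bounded $z$ with $|\im z|\ge1/(NL)$ and for $\varrho\ge1/N$,
\begin{equation}\label{eq:apriori}
|G|_{ii}\prec1,\qquad\big\|P_x^{1/2}\,|G|\,\one_{|\hat H-z|\ge\varrho}\,P_x^{1/2}\big\|\prec\frac1{N\varrho}+N^{-3\eps/2}.
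\end{equation}
All random quantities below are polynomially bounded, so exceptional events can be ignored in expectations.

\subsection{Eigenvectors}
Let $F=F_x=P_x-1/N$. We can write $F=\sum_uf_uP_u$, with $\sum_uf_u=0$ and $\sum_u|f_u|\le2$. Put $q=\Tr(F\,\im G\,F\,\im G)$. At $z=E+\ii\eta_1$, in terms of the eigenpairs of the matrix considered,
\begin{equation}\label{eq:near}
\sum_{|\lambda_k-E|,\,|\lambda_l-E|\le\eta_1}\langle\bv_k,F\bv_l\rangle^2\le4\eta_1^2\,q .
\end{equation}

\begin{claim}\label{cl:que}
For the matrices \eqref{eq:family} with $t'\ge t-\tau$, we have $\E q\prec\psi^{5/2}$ at $z=E+\ii\eta_1$, uniformly for bounded $E$.
\end{claim}

\noindent\emph{Proof of the claim.} We follow the flow of Theorem \ref{th:flow} from the time $s_1$ at which $\eta_{s_1}=N^{-1+\eps}$. For $s\ge s_1$, the matrix $H_s$ has a law of the form \eqref{eq:family}, and
\[
\ell_s=N,\qquad N^{-\eps}\le\vfi_s\le\psi,\qquad d_s\lesssim\psi^{9/10},\qquad e_s\lesssim\psi^{7/8}.
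\]
By Lemma \ref{lem:kernels}, the entries of $\bar Tf$ and $\bar Rf$ are $\prec N/W^2\le N^{-2\eps}$. Since $q=\frac12\langle f,(T-\re R)f\rangle$, we have w.o.p.
\begin{equation}\label{eq:q0}
\|Tf\|_\infty+\|Rf\|_\infty+q\prec\vfi_s\psi^{7/8}.
\end{equation}
In particular $q\prec N^{-\eps}$ at time $s_1$. It thus suffices to show that the drift of $q$ is $\prec\psi^{5/2}/\eta_s$.

We have $\pm\im(G\cD G)\le\|\cD\|\im G/\eta_s$ and $F(\im G)F\ge0$. So the term in $\cD$ is at most $2\|\cD\|q/\eta_s\prec\psi^{5/2}/\eta_s$.

The second order terms are of the form $\Tr(Z_1\,\ud V\,Z_2\,\ud V)$ or $\Tr(Z_1\,\ud\Gamma\,Z_2\,\ud\Gamma)$. Each $Z_j$ is a product $Z=G^\flat FG^\#$ with $G^\flat,G^\#\in\{G,G^*\}$, and $\|Z\|_\HS^2=q/\eta_s^2$. By \eqref{eq:N}, these terms are controlled by
\[
\sum_u|\Tr P_uZ|^2+\frac\kappa N\|Z\|_\HS^2+\sum_u\|Z^{(u)}\|_\HS^2 .
\]
By \eqref{eq:q0}, the first two summands are $\prec\psi^{11/4}/\eta_s$.

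For the third, split $G^\flat=G_{\rm n}+G_{\rm f}$ according to whether $|H_s-z_s|<\psi^{-1/4}\eta_s$ or not. Note that $|G_{\rm n}|\le\psi^{-1/4}\eta_s|G|^2$. By \eqref{eq:apriori} with $\varrho=\eta_s$, the contribution of $G_{\rm n}$ is at most
\[
\max_u\big\|P_u^{1/2}|G|^{1/2}\big\|^2\ \big\||G_{\rm n}|^{1/2}FG^\#\big\|_\HS^2\prec\vfi_s\psi^{-1/4}\,q/\eta_s\prec\psi^{21/8}/\eta_s .
\]
By \eqref{eq:apriori} with $\varrho=\psi^{-1/4}\eta_s$, the contribution of $G_{\rm f}$ is at most
\[
4\max_{u,v}\|P_u^{1/2}G_{\rm f}P_v^{1/2}\|^2\,\|P_v^{1/2}G\|_\HS^2\prec(\vfi_s\psi^{1/4})^2/\eta_s\le\psi^{5/2}/\eta_s .
\]
This proves the claim. \hfill$\square$

\medskip
By \eqref{eq:entries} and Lemma \ref{lem:compare}, the bound of the claim also holds for $H$. We sum \eqref{eq:near} over $O(1/\eta_1)$ energies covering $I$. The left-hand side in Part a) is then $\prec N^2\eta_1\psi^{5/2}=N\psi^{3/2}$, which proves Part a).

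\subsection{Eigenvalues}
For $0\le\vartheta\le1$, let
\[
H^\vartheta=H_0+V_{t-\vartheta\tau}+\sqrt{\vartheta\tau}\,\Gamma,\qquad\text{so that }H^0=H' .
\]
We show that $H$ and $H^1$ have the same local statistics, and then identify those of $H^1$.

Test functions $O$ can be approximated uniformly by combinations of tensor products, with supports in a fixed compact set. It is therefore enough to compare the expectations of finite products of statistics $\Tr f(N(\cdot-E))$, with $f\in C_c^\infty(\R)$. Put $m(z)=N^{-1}\Tr G(z)$ and $\sigma=\delta\mu/5$. We use the Helffer--Sj\"ostrand formula with an almost analytic extension of high order. It writes each such statistic, up to a deterministic error $O(N^{-D})$, as an integral of $m(E+\zeta/N)$ against a bounded measure carried by $\{|\zeta|\le C,\ |\im\zeta|\ge N^{-\sigma}\}$. So we need only compare
\[
\E\prod_am(z_a),\qquad|z_a-E|\le C/N,\quad|\im z_a|\ge N^{-1-\sigma}.
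\]

\medskip
\noindent\emph{From $H$ to $H^0$.} Theorems \ref{th:deloc} and \ref{th:local}, applied with the exponent $\sigma$, show that $|G(z_a)|_{ii}\le N^{4\sigma}\le L^{4/5}$ w.o.p. for $H$. We conclude by Lemma \ref{lem:compare}.

\medskip
\noindent\emph{From $H^0$ to $H^1$.} Write $G_a=G(z_a)$. By \eqref{eq:apriori}, all $m(z_a)$ and all entries of $G_a$ are $\prec1$, and $|G_a|^2\le NL|G_a|$. By Gaussian integration by parts, $\partial_\vartheta\E\prod_am(z_a)$ is a finite sum of expectations of the quantities
\[
\frac\tau N\sum_{i,j}c_{ij}\big[(G_a^2)_{ii}(G_a)_{jj}+(G_a^2)_{ij}(G_a)_{ij}\big],\qquad\frac\tau{N^2}\sum_{i,j}c_{ij}(G_a^2)_{ij}(G_b^2)_{ij},
\]
multiplied by factors that are $\prec1$. Here
\[
c_{ij}=\frac1N-\tilde S_{ij}=S^\circ_{ij}-\sum_xF_x(i)F_x(j).
\]
The part $S^\circ$ contributes $\prec\tau N/W\prec1/W$. Since $\Tr F_xG_a\prec1$, the remaining part is
\[
\prec\tau\max_{x,a,b}\E\Big[\,|\Tr F_xG_a^2|+\Tr\big(F_x|G_a|^2F_x|G_b|\big)\Big].
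\]
We split each resolvent according to whether $|H^\vartheta-E|\le\eta_1$ or not. We use \eqref{eq:near} when only near parts occur, and \eqref{eq:apriori} otherwise. This gives
\[
\Tr F_xG_a^2\prec N^2\eta_1\sqrt q+N\psi,\qquad\Tr\big(F_x|G_a|^2F_x|G_b|\big)\prec N^3\eta_1^2q+N\psi .
\]
By Claim \ref{cl:que}, both expectations are $\prec N\psi^{1/4}$. As $\tau\prec1/N$, the derivative tends to $0$, uniformly in $\vartheta$.

\medskip
\noindent\emph{The matrix $H^1$.} We use the following case of \cite[Th. 2.2]{LSY}. Let $B$ be a deterministic symmetric matrix with $\|B\|\le N^C$, and let $m_B$ be its Stieltjes transform. Suppose that $\im m_B(E'+\ii y)\asymp1$ for $|E'-E|\le N^{-1/10}$ and $y_0\le y\le10$, where $y_0\ge N^{-1+c}$. Suppose also that $N^cy_0\le\tau\le N^{-1/2}$. Then the correlation functions of $B+\sqrt\tau\,\Gamma$ at $E$ converge vaguely to those of the GOE, when rescaled by the density $\rho_B(E)$ of the free convolution of the spectral measure of $B$ with the semicircle law of variance $\tau$.

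We condition on $B=H_0+V_{t-\tau}$, and take $y_0=\tau/L$. For a suitable $C$, the norm bound fails with probability at most $N^{-k-1}$, which is negligible for $k$-point statistics. By Theorem \ref{th:flow} without GOE component and by \eqref{eq:rho}, w.o.p.
\[
\im m_B(E'+\ii y_0)=\pi\rho_\al(E')+o(1)\qquad\text{for }|E'-E|\le1 .
\]
The Poisson formula then gives the required bounds for $y_0\le y\le10$. It also gives $\im m_B(\zeta)\to\pi\rho_\al(E)$ when $\zeta\to E$ with $\im\zeta\ge y_0$.

Finally, $\pi\rho_B(E)=\im m_B(\zeta)$, where $\zeta=E+\tau m_B(\zeta)$ satisfies $|\zeta-E|\le\sqrt\tau$ and $\tau\int|x-\zeta|^{-2}\ud\mu_B(x)\le1$, with $\mu_B$ the spectral measure of $B$. At height $y_0$ the last expression is of order $L$, and it decreases with the height. Hence $\im\zeta\ge y_0$ and $\rho_B(E)\to\rho_\al(E)$. This proves Part b). \hfill$\square$

\section{Appendix}

\subsection{Decay and concentration away from the real axis}\label{sec:conc}

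\begin{lem}\label{lem:conc}
Let $h\in[1/L,h_0]$ and $\im z\ge2L^{-2}$, and consider the resolvent of $H_0$ or of $H'$ at $z$. Then w.o.p., for $K=T,R$,
\[
m_x-\E m_x\prec W^{-1/2},\qquad K_{xy}-\E K_{xy}\prec W^{-3/2},
\]
and $|K_{xy}|\le e^{-L/2}$ when $|x-y|\ge2WL^6$. For such $x,y$, we thus have $\E K_{xy}=O(N^{-D})$ for every $D$.
\end{lem}

\begin{proof}
Call the matrix $M$. Its entries satisfy $\p(|M_{ij}|>x)\lesssim1/(Wx)$ for $x\ge2$, and $\E\min(M_{ij}^2,L^2)\lesssim L/W$. Join $i$ and $k$ when $|M_{ik}|>L$. The expected number of trees on $p$ vertices in this graph is at most $N(C/L)^{p-1}$. So w.o.p. all components have at most $L$ vertices. By Bernstein's inequality, we also have $\sum_k\min(M_{ik}^2,L^2)\le L^3$ for all $i$, w.o.p.

We use a Combes--Thomas argument with a weight that is constant on components. Fix $j$, and let $\gamma_i$ be the distance from $j$ to the component of $i$, divided by $WL^5$. Then $|\gamma_i-\gamma_k|\le3L^{-4}$ for $|i-k|\le W$. Given the absolute values of the entries, $e^\gamma Me^{-\gamma}-M$ is a matrix Rademacher series with variance parameter $O(L^{-5})$. Its norm is thus at most $L^{-2}$ w.o.p. \cite[Th. 1.5]{Tropp}. Hence $\|e^\gamma Ge^{-\gamma}\|\le L^2$, and
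\[
|G_{ij}|\le L^2\exp\big(1-|i-j|/(WL^5)\big).
\]
This proves the decay.

The same bound holds for the restriction of $M$ to $\{i:|i-x|\le WL^7\}$. All entries of $M$ are at most $e^{L/4}$ w.o.p. By the resolvent identity, this restriction therefore changes $m_x$ and $K_{xy}$ by $O(N^{-D})$. The restricted matrix consists of $O(WL^7)$ independent half-rows. Changing one of them modifies its resolvent by a matrix of rank at most $2$ and norm at most $L^2$. This modifies $m_x$ by $\prec1/W$ and $K_{xy}$ by $\prec1/W^2$. We conclude by the bounded differences inequality.
\end{proof}

\subsection{The density of states}\label{sec:density}
Let $m_\al$ be the Stieltjes transform of $\mu_\al$.

\begin{propo}\label{prop:density}
The mean spectral measure of $H$ converges to $\mu_\al$. The function $\im m_\al$ extends continuously to the closed upper half-plane, and its boundary value $\pi\rho_\al$ is positive everywhere. For $h=1/L$, the number $\bar m$ of Section \ref{sec:prelim} satisfies $\im\bar m-\im m_\al(z)\to0$, uniformly in $t'$ and in bounded $z\in\C^+$.
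\end{propo}

\begin{proof}
\emph{Weak convergence.} Removing the entries larger than a constant $B$ is a perturbation of expected rank $O(NB^{-\al})$. The moments of the truncated matrix converge to sums over trees, in which an edge crossed $2k$ times has weight $\al B^{2k-\al}/(2k-\al)$. These limits satisfy Carleman's condition and do not depend on $W$. So the limit law is that of full matrices, which is $\mu_\al$ \cite{BAG}.

\medskip
\noindent\emph{Approximation at scale $h$.} Let $h\in[1/L,h_0]$, let $\nu$ be the mean spectral measure of $H_0$, and let $\fm_h$ be the Stieltjes transform of its free convolution with the semicircle law of variance $t=h^\theta$. Recall from \cite{Biane} that $\fm_h(z)=m_0(\zeta)$, where $\zeta\in\C^+$ is the unique solution of $\zeta-tm_0(\zeta)=z$. Put $y_h=h^{(1+\theta)/2}$ and $m_N(z)=\E N^{-1}\Tr(H-z)^{-1}$. We claim that, for $n$ large,
\begin{equation}\label{eq:fc}
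|m_N(z)-\fm_h(z)|\lesssim h\qquad(\im z\ge y_h).
\end{equation}
Let $\tilde m$ be the analogue of $m_N$ for $H'$. By \eqref{eq:swap}, $|m_N-\tilde m|\lesssim h^{2n}y_h^{-2n-3}\le h$. Gaussian integration by parts in $V$ gives
\[
(H_0-z-t\tilde m)\,\E_VG=1+t\,\E_V[\cD G],
\]
with $\cD$ as in \eqref{eq:ito} and $\bar m$ replaced by $\tilde m$. By Lemma \ref{lem:conc} and the bound $\omega\le L/W$, we have $\E\|\cD\|\prec W^{-1/2}$. So $\zeta=z+t\tilde m$ solves $\zeta-tm_0(\zeta)=z'$, with $z'-z\prec W^{-1/2}$. Hence $\tilde m-\fm_h(z')$ and $\fm_h(z')-\fm_h(z)$ are $\prec W^{-1/2}$, and \eqref{eq:fc} follows.

\medskip
\noindent\emph{An upper bound.} Write $\zeta=u+\ii y$ and $\rho=\im\fm_h(z)$, so that $y=\im z+t\rho$. Then $t|m_0'(\zeta)|\le t\rho/y<1$ and $\fm_h'=m_0'/(1-tm_0')$. It follows that
\[
\partial_{\im z}\,\rho=\re\fm_h'\ge-\frac1{2t}.
\]
Let $M_h=\sup_{\C^+}\im\fm_h\le t^{-1/2}$ and $c=(1-\theta)/2$, so that $y_h/t=h^c$. The last inequality and \eqref{eq:fc} give $M_{h'}\le M_h+O(h^c)$ for $h'\in[h/2,h]$. Summing over dyadic scales, we see that all $M_h$ are bounded by a constant $M$.

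\medskip
\noindent\emph{Regularity.} Let $\varrho=4My/\rho\ge y$. The point $u+\ii\varrho$ is also of the form $\zeta(z'')$ with $z''\in\C^+$, so $\im m_0(u+\ii\varrho)\le M$. Hence
\[
\int_{|x-\zeta|>\varrho}\frac{\ud\nu(x)}{|x-\zeta|^2}\le\frac{2M}\varrho=\frac\rho{2y},\qquad\text{while}\qquad\int\frac{\ud\nu(x)}{|x-\zeta|^2}=\frac\rho y .
\]
Therefore
\[
\re\big(1-tm_0'(\zeta)\big)=\frac{\im z}y+2ty^2\int\frac{\ud\nu(x)}{|x-\zeta|^4}\ge\frac{\im z}y+\frac{t\rho^3}{16M^2y}\ge\frac{\rho^2}{16M^2}.
\]
So $(\im\fm_h)^3$ is $48M^2/t$-Lipschitz on $\C^+$. We move up by $\ii y_h$, use \eqref{eq:fc}, and sum over dyadic scales. This gives, for $1/L\le h'\le h\le h_0$ and all $z\in\C^+$,
\[
\big|(\im\fm_{h'}(z))^3-(\im m_N(z+\ii y_h))^3\big|\lesssim h^c .
\]
Comparing two fixed values of $h$ and letting $N\to\infty$ shows that $\im m_\al(\cdot+\ii y)$ converges uniformly as $y\to0$. This is the continuity statement. Taking $h'=1/L$, then $N\to\infty$, then $h\to0$, proves the convergence of $\im\bar m$ when $t'=t$.

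For general $t'$, let $\fm^{t'}$ be the transform obtained with variance $t'$. Then $\fm^t(z)=\fm^{t'}(z+(t-t')\fm^t(z))$, and the shift is $\prec N^{-1/2}$. The Lipschitz bound above applies to $\fm^{t'}$ with $M=t'^{-1/2}\prec1$, and the convergence follows.

\medskip
\noindent\emph{Positivity.} By \cite{BAG,BG} (see also \cite[Sec. 2]{ALY}), for $z\in\C^+$ there is $\mathsf y$ with $|\arg\mathsf y|\le\pi\al/4$ such that
\[
m_\al(z)=\ii\int_0^\infty e^{\ii uz}\phi(u)\,\ud u,\qquad\mathsf y=\frac1{\Gamma(\al/2)}\int_0^\infty u^{\al/2-1}e^{\ii uz}\phi(u)\,\ud u,
\]
where $\phi(u)=\exp(-\Gamma(1-\al/2)\,\mathsf y\,u^{\al/2})$ and $\Gamma$ is here Euler's function. This $\phi$ is the characteristic function, on $u>0$, of a real strictly $\al/2$-stable variable $X$. So the second equation reads $\mathsf y=\E(-\ii(z+X))^{-\al/2}$. Its real part is at least $\cos(\pi\al/4)\,\E|z+X|^{-\al/2}$, so $\mathsf y$ stays away from $0$ for bounded $z$. The integral form gives $|\mathsf y|\lesssim1/\re\mathsf y$, so $\mathsf y$ is also bounded.

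Let $z\to E\in\R$ along a sequence on which $\mathsf y$ converges. Then $\rho_\al(E)$ is the density at $-E$ of the limiting variable $X$. If it vanishes, then $X$ is one-sided and, up to symmetry, $X\ge0$ and $E\ge0$. Now $X\ge0$ means that $\arg\mathsf y=-\pi\al/4$, whereas $\E(-\ii(E+X))^{-\al/2}$ has argument $+\pi\al/4$. This is a contradiction.
\end{proof}

\subsection{The deterministic kernels}

\begin{lem}\label{lem:kernels}
There is a constant $C_0$, independent of $\delta$ and $n$, such that for all $s\le t'$,
\begin{gather*}
0\le\bar T_s(x,y)\le L^{C_0}\vfi_sw_s(x-y),\\
\bar T_s(x,a)-\bar T_s(x,b)\prec W^{-2}\min(|a-b|,\ell_s)\big(w_s(x-a)+w_s(x-b)\big),\\
\|\bar R_s\|_{\infty\to\infty}\prec1,\qquad\bar R_s(x,y)\prec1/W .
\end{gather*}
\end{lem}

\begin{proof}
Let $G=(H_0-z_0)^{-1}$. By translation invariance, $\bar T_0=S\,\E[G\circ G^*]$ and $\bar R_0=S\,\E[G\circ G]$. Thus $\bar T_0=(\rho/\eta_0)\Xi$, where $\Xi$ is the product of $S$ with a symmetric stochastic circulant matrix. We have
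\[
\bar T_s=\frac\rho{\eta_0}\sum_{k\ge1}\Big(1-\frac{\eta_s}{\eta_0}\Big)^{k-1}\Xi^k .
\]
The symbol of $S$ satisfies $0\le\hat S(p)\le(1+cW^2p^2)^{-1}$ for $|p|\le\pi$. By Fourier inversion, the entries of $S^k$ are $\lesssim1/(W\sqrt k)+1/N$, and their nearest neighbour increments are $\lesssim\log N/(W^2k)$. The same then holds for $\Xi^k$. Summing over $k$, the entries of $\bar T_s$ are $\prec\vfi_s$ and their increments are $\prec W^{-2}$.

By Lemma \ref{lem:conc}, a step of the random walk $\Xi$ exceeds $2WL^6$ with probability $O(N^{-D})$. The terms with $k\ge L/\eta_s$ are negligible. By Hoeffding's inequality, $\bar T_s(x,y)=O(N^{-D})$ for $|x-y|\ge L^8\ell_s$. At smaller distances, $1\prec w_s$. This proves the first bound, and the second when $|a-b|\le\ell_s$. If $|a-b|>\ell_s$, then $\vfi_s=\ell_s/W^2$, and the second bound follows from the first.

The symbol of $\bar R_0$ is $\hat S(p)\sum_j\E G_{0j}^2\cos(pj)$. We treat the term $j=0$ separately, using $\re G_{00}^2=|G_{00}|^2-2(\im G_{00})^2$. The real part of the sum is then at most $\rho/\eta_0-2\rho^2$. Since $s\le\eta_0/\rho$, the symbol of $1-s\bar R_0$ has real part at least $\min(1,2\rho\eta_0)\gtrsim1/L$.

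The entries of $\bar R_0$ are $\prec1/W$, and are negligible beyond distance $2WL^6$. So its kernel $k(x)=\bar R_0(0,x)$ satisfies $\|k\|_2\prec W^{-1/2}$ and $\|\,|x|k\|_2\prec W^{1/2}$. Multiplication by $N(e^{2\pi\ii x/N}-1)$, whose modulus is of order $|x|$, acts on symbols as a finite difference. By Plancherel's formula, the kernel of $\bar R_s$ therefore obeys the same two bounds. The Cauchy--Schwarz inequality gives $\|\bar R_s\|_{\infty\to\infty}\prec1$. The entrywise bound follows from $\bar R_s=\bar R_0+s\bar R_0\bar R_s$.
\end{proof}

\subsection{A bound for matrix martingales}
The following continuous time version of the inequalities in \cite{Tropp} is standard.

\begin{lem}\label{lem:mart}
Let $Z$ be a continuous martingale with values in the $p\times p$ complex matrices, with $Z_0=0$. Suppose that $\ud Z\,\ud Z^*$ and $\ud Z^*\ud Z$ are at most $v_s\,\ud s$, with $v$ deterministic. Then
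\[
\p(\|Z_s\|\ge x)\le2p\exp\Big(-\frac{x^2}{2\int_0^sv}\Big).
\]
\end{lem}

\begin{proof}
Let $\hat Z=\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$. For Hermitian matrices $A$ and $B$, we have $\partial_u^2\Tr e^{A+uB}|_{u=0}\le\Tr e^AB^2$. By It\^o's formula, $\Tr\exp(\lambda\hat Z_s-\frac{\lambda^2}2\int_0^sv)$ is therefore a supermartingale. We apply Markov's inequality and optimize over $\lambda$.
\end{proof}

\end{document}
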